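\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{problem}[equation]{Problem}
\newenvironment{subsec}[1]
 {\refstepcounter{equation}\par\medskip\noindent{\bf\theequation.\ #1}\ }
 {\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\conv}{\operatorname{conv}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Injectivity of local quasi-isometries of balls in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

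\begin{document}
\maketitle

\begin{center}{\large Summary}\end{center}
\medskip

This paper deals with F.~John's problem on local homeomorphisms that stretch
lengths by factors between $m$ and $M$. We prove that such a mapping of a ball
is injective whenever $M/m\le2$. This holds in $\R^n$ for every $n\ge2$ and in
Hilbert space, and the constant $2$ is sharp in each of these spaces. For
$M/m<2$ we obtain a global bilipschitz estimate of the correct order in
$2m-M$. For large $M/m$ we show that the radius of injectivity in the unit
ball is asymptotic to $\pi m/M$.

\section{Introduction}

Conditions under which a locally injective mapping is injective form a
classical part of geometric function theory. For mappings with bounded
stretching the subject was founded by John \cite{j1}, \cite{j2}, who was
motivated by nonlinear elasticity: how much strain does it take to bring two
points of a body together? Later landmarks are the injectivity theorem of
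Martio and Sarvas \cite{ms} for uniform domains and Gehring's characterization
of quasidisks by this kind of rigidity \cite{geh}. An account of John's theory
is given in \cite[Chapter 14]{bl}.

Throughout, $X$ is a real Hilbert space with $2\le\dim X\le\infty$, and
$B(x,r)$ is an open ball in $X$. The target $(Y,d)$ is a complete
$\mathrm{CAT}(0)$ space. The main case is $Y=X$, but $Y$ may also be, for
instance, a Hadamard manifold.

\begin{definition}
Let $G\subset X$ be a domain and $0<m\le M$. A mapping $f:G\to Y$ is an
\emph{$(m,M)$-isometry} if every $x\in G$ has an open neighborhood which $f$
maps homeomorphically onto an open subset of $Y$, and
$$
m\le\liminf_{y\to x}\frac{d(f(y),f(x))}{|y-x|}\le
\limsup_{y\to x}\frac{d(f(y),f(x))}{|y-x|}\le M .
$$
\end{definition}

For example, a $C^1$ mapping of a domain of $\R^n$ into $\R^n$ is an
$(m,M)$-isometry if all singular values of its derivative lie in $[m,M]$. The
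following problem goes back to \cite{j2}.

\begin{problem}\label{johnprob}
Find the largest $\mu=\mu(X)$ such that every $(m,M)$-isometry of a ball of
$X$ into $X$ with $M/m<\mu$ is injective.
\end{problem}

The classical winding maps give $\mu\le2$, see Example \ref{winding}. John
\cite{j2} proved that $\mu\ge\sqrt2$. Gevirtz improved this to
$\mu\ge1.439\ldots$ in $\R^n$ \cite{g1}, and then to
$\mu\ge\sqrt{1+\sqrt2}=1.553\ldots$ in all Hilbert spaces \cite{g3}. We know
of no better published bound. Gevirtz \cite{g2} also found the sharp constant
for a related problem, in which the lower bound is imposed on the change of
volume. Our first theorem shows that $\mu(X)=2$ for every $X$.

\begin{theorem}\label{main}
Let $G\subset X$ be a ball or a half-space, and let $f:G\to Y$ be an
$(m,M)$-isometry with $M\le2m$. Then $f$ is injective. If $M>2m$, there is an
$(m,M)$-isometry of $G$ into $X$ which is not injective.
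\end{theorem}

Below the critical ratio the mapping is globally bilipschitz.

\begin{theorem}\label{bilip}
Let $G\subset X$ be a ball or a half-space, and let $f:G\to Y$ be an
$(m,M)$-isometry with $\lambda=M/m\le2$. Then for all $a,b\in G$
\begin{equation}\label{twopoint}
d(f(a),f(b))\ge c\,\lambda(2-\lambda)\,m\,|a-b|,
\end{equation}
where $c=1/2$ for a ball and $c=\pi/4$ for a half-space. In neither case can
$c\,\lambda(2-\lambda)$ be replaced by a number larger than
$\sin(\lambda\pi/2)$.
\end{theorem}

Since $\sin(\lambda\pi/2)\le\lambda(2-\lambda)$, the estimate for a half-space
is within a factor $4/\pi$ of the best possible one. It is asymptotically
sharp as $\lambda\to2$.

For an arbitrary ratio $M/m$, John \cite{j1} proved that an $(m,M)$-isometry
of $B(0,1)$ is injective in $B(0,m/M)$. His result holds in Banach spaces. In
Hilbert spaces we gain a factor which tends to $\pi$, and this factor is
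optimal.

\begin{theorem}\label{radius}
Let $f:B(0,1)\to Y$ be an $(m,M)$-isometry and $\lambda=M/m$. If $0<\rho\le1$
and
\begin{equation}\label{radcond}
\lambda^2\le\frac4\rho+\pi^2\Big(\frac1\rho-1\Big)^2,
\end{equation}
then $f$ is injective in $B(0,\rho)$. For $\lambda\ge2$, let $\rho(\lambda)$
be the largest $\rho\le1$ such that all $(1,\lambda)$-isometries of $B(0,1)$
into $X$ are injective in $B(0,\rho)$. Then $\rho(2)=1$ and
$$
\frac{\pi}{\pi+\lambda}\le\rho(\lambda)\le\sin\frac\pi\lambda .
$$
In particular, $\lambda\rho(\lambda)\to\pi$ as $\lambda\to\infty$.
\end{theorem}

All three theorems are reduced to one extremal problem in the plane. Suppose
that $f(a)=f(b)$, and join $a$ to $b$ by a circular arc. The image of the arc
is a loop. By Reshetnyak's majorization theorem it is spanned by a
$1$-Lipschitz image of a convex plane disk. We lift as much of this disk as
possible through $f$. What remains is a convex set whose extreme points, apart
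from the base point of the loop, correspond to points of $\partial G$. The
loop goes around this set and keeps at a prescribed distance from it. We show
that it is too short to close up.

The continuation of a local inverse until it reaches the boundary is John's
basic tool \cite{j1}. The lower bound for the length of the loop is akin to
the solution of Gehring's problem on linked curves \cite{es}, where the
prescribed distance is constant. The main new point is the monotone quantity
(\ref{Edef}), which deals with a variable distance without loss.

The plane problem is set up in Section 2 and solved in Section 3. The lifting
is carried out in Section 4, and the theorems are proved in Sections 5 and 6.

\section{Convex disks and obstacles}

We identify $\R^2$ with $\C$ and write
$\langle y,y'\rangle=\re(y\,\overline{y'})$. We set $J=[-\pi/2,\pi/2]$.

A continuous path $\alpha$ in a metric space is $L$-Lipschitz as soon as
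$\limsup_{t'\to t}d(\alpha(t'),\alpha(t))/|t'-t|\le L$ for every $t$. Hence,
if $f$ is a $(1,M)$-isometry and $\alpha$ is a continuous path in its domain,
then
\begin{equation}\label{paths}
\operatorname{Lip}(\alpha)\le\operatorname{Lip}(f\circ\alpha)\le
M\operatorname{Lip}(\alpha).
\end{equation}

The following is the only property of $Y$ that we need, besides the existence
of geodesics.

\begin{theorem}[Reshetnyak \cite{r}; see also {\cite[Chapter 9]{akp}}]\label{resh}
For every closed rectifiable curve in $Y$ there are a compact convex set
$D\subset\C$ and a $1$-Lipschitz mapping $\Phi:D\to Y$ which maps the boundary
curve of $D$ onto the given curve and preserves the length of each of its
subarcs.
\end{theorem}

Here $D$ may be a segment, whose boundary curve is the segment traversed
twice.

\begin{subsec}{Obstacles.}\label{setting}
Let $D\subset\C$ be a compact convex set with interior points. Let
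$\Gamma:J\to\partial D$ be a path which runs clockwise from
$p_-=\Gamma(-\pi/2)$ to $p_+=\Gamma(\pi/2)$ and is injective on $\inte J$. We
assume that $\partial D$ is the disjoint union of $\Gamma(\inte J)$ and the
segment $I=[p_-,p_+]$. The case $p_-=p_+$ is allowed.

A compact convex set $K$ is called an \emph{obstacle} if
$$
I\subsetneq K\subset\conv(I\cup Q)
$$
for some compact convex set $Q\subset\inte D$. Then $K\cap\partial D=I$. The
boundary curve of $K$ consists of $I$ and a clockwise arc from $p_-$ to $p_+$
through $\inte D$. (If $K$ is a segment, this arc runs along $K$ and back.)
The tangent rays of the arc at $p_-$ and $p_+$ point into
$\conv(I\cup Q)\setminus I$, so they meet $\inte D$.

Let a support line of $K$ roll along this arc, from the tangent at $p_-$ to
the tangent at $p_+$. We denote by $F$ the point of contact, by $s$ the arc
length from $p_-$ to $F$, by $e=\exp(-i\psi)$ the direction of the line, and
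by $n=ie$ the outer normal. As parameter we use the arc length
$\sigma\in[0,\Sigma]$ of the parallel curve $F+n$. Then $s$ and $\psi$ are
nondecreasing Lipschitz functions of $\sigma$, and almost everywhere
\begin{equation}\label{frenet}
F'=s'e,\qquad e'=-\psi' n .
\end{equation}
We call $\sigma$ \emph{extreme} if $0<\sigma<\Sigma$ and $F(\sigma)$ is an
extreme point of $K$. Such parameters exist, because $K\ne I$. Near any other
$\sigma\in(0,\Sigma)$ the function $\psi$ is constant.

Each of the support lines meets $\inte D$. So the cap
$$
D_\sigma=\{y\in D:\langle y-F(\sigma),n(\sigma)\rangle>0\}
$$
is a nonempty convex subset of $D\setminus K$, and $F(\sigma)$ lies in its
closure. The set of those $\tau$ for which $\Gamma(\tau)\in D_\sigma$ is an
interval $(\tau_-(\sigma),\tau_+(\sigma))$, whose closure we denote by
$J_\sigma$. Thus
$$
u(\sigma,\tau):=\langle\Gamma(\tau)-F(\sigma),n(\sigma)\rangle\ge0
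\quad\mbox{for }\tau\in J_\sigma .
$$
The points $\Gamma(\tau_+)$ and $\Gamma(\tau_-)$ lie on the support line,
ahead of $F$ and behind $F$, respectively:
\begin{equation}\label{ends}
\Gamma(\tau_\pm)-F=\pm|\Gamma(\tau_\pm)-F|\,e .
\end{equation}
As the line turns clockwise about its point of contact, both points move
clockwise. Hence $\tau_-$ and $\tau_+$ are continuous and nondecreasing. Also
$\tau_-(0)=-\pi/2$ and $\tau_+(\Sigma)=\pi/2$.
\end{subsec}

\section{An extremal problem in the plane}

For $1\le\lambda\le2$ we write
$$
\kappa=\tfrac12\lambda(2-\lambda),\qquad\mbox{so that}\quad
0\le\kappa\le\tfrac12,\quad(\lambda-1)^2=1-2\kappa .
$$

\begin{theorem}\label{plane}
In the setting of \ref{setting}, let $\Gamma$ be $\lambda$-Lipschitz,
$1\le\lambda\le2$, and let $K$ be an obstacle. Suppose that
$x:[0,\Sigma]\to\R$ satisfies
\begin{equation}\label{xlip}
x(0)=-1,\quad x(\Sigma)=1,\quad
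|x(\sigma)-x(\sigma')|\le|s(\sigma)-s(\sigma')|,
\end{equation}
and that for all extreme $\sigma$ and all $\tau\in J_\sigma$
\begin{equation}\label{far}
|\Gamma(\tau)-F(\sigma)|^2>(\sin\tau-x(\sigma))^2+\cos^2\tau .
\end{equation}
Then $|p_+-p_-|>\pi\kappa$. In particular, $\Gamma$ is not closed.
\end{theorem}

The right side of (\ref{far}) is the squared distance from the point
$(\sin\tau,\cos\tau)$ of the unit semicircle to the point $(x,0)$. The
limiting configuration to keep in mind is $\lambda=2$, with $\Gamma$ the unit
circle and $K$ one of its radii.

We first match points of $\Gamma$ with support lines of $K$. This removes $x$
and $F$ from the problem. A dot denotes the derivative with respect to the
parameter $v$ below.

\begin{lemma}\label{coupling}
Under the hypotheses of Theorem \ref{plane} there is a path
$v\mapsto(\sigma(v),\tau(v))$, $0\le v\le V$, from $(0,-\pi/2)$ to
$(\Sigma,\pi/2)$, with nondecreasing Lipschitz coordinates, and there is a
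closed set $Z\subset[0,V]$ containing $0$ and $V$, with the following
properties.
\begin{enumerate}
\item Almost everywhere on $Z$
\begin{equation}\label{key}
\langle\dot\Gamma,e\rangle\ge(\dot\tau+\dot\psi)\cos\tau ,
\end{equation}
with strict inequality where $\dot\psi>0$.
\item On each component of $[0,V]\setminus Z$, called a \emph{gap}, $\sigma$
is constant and $\tau$ runs through an interval $(\tau_1,\tau_2)$ with
$\tau_1<\tau_2$ and
\begin{equation}\label{gap}
\langle\Gamma(\tau_2)-\Gamma(\tau_1),e\rangle=\sin\tau_2-\sin\tau_1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Lipschitz function
$$
T(\sigma,\tau)=\sin\tau-x(\sigma)-\langle\Gamma(\tau)-F(\sigma),e(\sigma)\rangle .
$$
It vanishes at $(0,-\pi/2)$ and at $(\Sigma,\pi/2)$. By (\ref{frenet}) we have
$\partial T/\partial\sigma=s'-x'+u\psi'$. So, by (\ref{xlip}), $T$ is
nondecreasing in $\sigma$ as long as $\tau\in J_\sigma$.

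We claim that for all $\sigma$
\begin{equation}\label{signs}
T(\sigma,\tau_-(\sigma))\ge0\ge T(\sigma,\tau_+(\sigma)).
\end{equation}
For extreme $\sigma$ this follows from (\ref{ends}) and (\ref{far}). Any other
$\sigma\in(0,\Sigma)$ lies in an interval $[\sigma_1,\sigma_2]$ on which the
support line is fixed, where $\sigma_1$ is extreme or $0$, and $\sigma_2$ is
extreme or $\Sigma$. Then $T(\sigma,\tau_-)\ge T(\sigma_1,\tau_-)\ge0$ and
$T(\sigma,\tau_+)\le T(\sigma_2,\tau_+)\le0$. For $\sigma=0$ and
$\sigma=\Sigma$ the claim follows by continuity.

Now put
$$
\tau^*(\sigma)=\max\{\tau\in J_\sigma:T(\sigma,\tau)\ge0\}.
$$
By (\ref{signs}) we have $T(\sigma,\tau^*(\sigma))=0$. Also
$\tau^*(\Sigma)=\pi/2$. The function $\tau^*$ is nondecreasing. Indeed, let
$\sigma<\sigma'$ and $\tau=\tau^*(\sigma)$. If $\tau\le\tau_-(\sigma')$, there
is nothing to prove. Otherwise $\tau\in J_{\sigma''}$ for all
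$\sigma''\in[\sigma,\sigma']$, so $T(\sigma',\tau)\ge0$ and
$\tau^*(\sigma')\ge\tau$.

Fill in the jumps of the graph of $\tau^*$ by segments, with the convention
$\tau^*(0-)=-\pi/2$. Parametrize the resulting path by $v=\sigma+\tau+\pi/2$.
The gaps are the open segments so inserted, and $Z$ is the rest. By
continuity, $T=0$ and $\tau\in J_\sigma$ on $Z$. Since $T=0$ at both ends of a
gap, we get (\ref{gap}).

Almost everywhere on $Z$ the derivative of $T$ along the path is zero. This
gives
$$
\langle\dot\Gamma,e\rangle=\dot\tau\cos\tau+\dot s-\dot x+u\dot\psi
\ge\dot\tau\cos\tau+u\dot\psi .
$$
At almost every point of $Z$ with $\dot\psi>0$ the parameter $\sigma$ is
extreme. There $T=0$ gives $|\Gamma-F|^2=(\sin\tau-x)^2+u^2$. Since $u\ge0$,
it follows from (\ref{far}) that $u>\cos\tau$. This proves (1).
\end{proof}

\begin{subsec}{Proof of Theorem \ref{plane}.}
We work along the path of Lemma \ref{coupling}. We have
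$|\dot\Gamma|\le\lambda\dot\tau$, and $\dot\psi=0$ in the gaps. So (\ref{key})
shows that $\dot\psi\le3\dot\tau$ almost everywhere in
$\{|\tau|\le\pi/3\}$. In particular $\psi$ is constant on $\{\tau=0\}$. We
rotate the plane so that this constant is $0$. Then $\tau\psi\ge0$ everywhere,
and $|\psi|\le3|\tau|$ for $|\tau|\le\pi/3$.

Let $\vartheta$ be the point of $J$ nearest to $\psi$, and define
\begin{equation}\label{Edef}
E=\re\Gamma-\big(1-\cos(\tau+\vartheta)\big)\cot\tau .
\end{equation}
The second term is taken to be $0$ where $\tau=0$. By the bound on $\psi$, the
function $E$ is Lipschitz in $v$. Moreover $E(V)-E(0)=\re(p_+-p_-)$. Since
$\tau$ increases by $\pi$ in total, it is enough to prove two statements.
\begin{itemize}
\item[(a)] Almost everywhere on $Z$ we have $\dot E\ge\kappa\dot\tau$, with
strict inequality where $\dot\tau>0$.
\item[(b)] The increment $\Delta E$ over a gap is larger than
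$\kappa(\tau_2-\tau_1)$.
\end{itemize}
On each of the intervals $\{\tau=0\}$ and $\{\tau=\pm\pi/2\}$ the function $E$
is constant. The substitution
$(v,\tau,\psi,\Gamma)\mapsto(-v,-\tau,-\psi,-\overline\Gamma)$ preserves
(\ref{key}) and (\ref{gap}), and it changes $E$ into $-E$. So it suffices to
treat the following four cases.

\smallskip
\emph{Case 1: a gap with $\tau_1\le0\le\tau_2$.} Here $\psi=0$ and $e=1$. We
have $\sin\tau-(1-\cos\tau)\cot\tau=\tan(\tau/2)$, so (\ref{gap}) gives
$$
\Delta E=\tan\frac{\tau_2}2-\tan\frac{\tau_1}2>\frac{\tau_2-\tau_1}2
\ge\kappa(\tau_2-\tau_1).
$$

\smallskip
\emph{Case 2: $0<\tau<\pi/2$ and $\psi\ge\pi/2$.} Here
$E=\re\Gamma-\cot\tau-\cos\tau$. Hence, on $Z$ and in the gaps alike,
$$
\dot E\ge\Big(\frac1{\sin^2\tau}+\sin\tau-\lambda\Big)\dot\tau .
$$
The factor of $\dot\tau$ is larger than $2-\lambda\ge\kappa$. This gives (a)
and (b).

\smallskip
\emph{Case 3: points of $Z$ with $0<\tau<\pi/2$ and $\psi<\pi/2$.} Put
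$\omega=\sin(\tau+\psi)/\sin\tau>0$. Then
$$
1-\omega e=-\frac{\sin\psi}{\sin\tau}\,\exp(-i(\tau+\psi)).
$$
We differentiate (\ref{Edef}), and then use (\ref{key}) and
$|\dot\Gamma|\le\lambda\dot\tau$:
\begin{align*}
\dot E&=\re\dot\Gamma-\omega(\dot\tau+\dot\psi)\cos\tau
+\frac{1-\cos(\tau+\psi)}{\sin^2\tau}\,\dot\tau\\
&\ge\langle\dot\Gamma,1-\omega e\rangle
+\frac{1-\cos(\tau+\psi)}{\sin^2\tau}\,\dot\tau\\
&\ge\frac{1-\cos\tau\cos\psi-(\lambda-1)\sin\tau\sin\psi}{\sin^2\tau}\,\dot\tau .
\end{align*}
By the Cauchy--Schwarz inequality the last numerator is at least
$$
1-\sqrt{1-2\kappa\sin^2\tau}\ge\kappa\sin^2\tau .
$$
It is larger than $\kappa\sin^2\tau$ unless $\lambda=2$ and $\psi=\tau$.
Almost everywhere on $\{\psi=\tau\}$ we have $\dot\psi=\dot\tau$. So if
$\dot\tau>0$ there, then (\ref{key}) is strict. This proves (a).

\smallskip
\emph{Case 4: a gap with $\tau_1>0$ and $\psi<\pi/2$.} Put
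$\delta=(\tau_2-\tau_1)/2$ and $\nu=\sin((\tau_1+\tau_2)/2)$, and let
\begin{align*}
S&=\sin\tau_2-\sin\tau_1, &
C&=\cos\tau_1-\cos\tau_2=2\nu\sin\delta,\\
P&=\cot\tau_1-\cot\tau_2, &
W&=\frac1{\sin\tau_1}-\frac1{\sin\tau_2}.
\end{align*}
Note that $S^2+C^2=4\sin^2\delta$. The vector $\Gamma(\tau_2)-\Gamma(\tau_1)$
has length at most $2\lambda\delta$, and by (\ref{gap}) its $e$-component is
$S$. So its real part is at least $S\cos\psi-B\sin\psi$, where
$B=\sqrt{4\lambda^2\delta^2-S^2}\ge C$. Since
$$
\big(1-\cos(\tau+\psi)\big)\cot\tau
=\cot\tau-\Big(\frac1{\sin\tau}-\sin\tau\Big)\cos\psi+\cos\tau\sin\psi ,
$$
we obtain
$$
\Delta E\ge P-W\cos\psi-(B-C)\sin\psi\ge P-\sqrt{W^2+(B-C)^2}.
$$
Define $N>0$ by
$$
N^2=P^2-W^2=\frac{4\sin^2\delta}{\sin\tau_1\sin\tau_2}=2P\tan\delta ,
$$
and put $q=(B-C)/N\ge0$. Then
\begin{equation}\label{gapq}
\Delta E\ge P-\sqrt{P^2-(1-q^2)N^2}\ge\frac{(1-q^2)N^2}{2P}=(1-q^2)\tan\delta .
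\end{equation}

It remains to estimate $q$. From
$\sin\tau_1\sin\tau_2=\nu^2-\sin^2\delta\le\nu^2\cos^2\delta$ we get
$\nu N\ge2\tan\delta$. From $B^2=4\lambda^2\delta^2-4(1-\nu^2)\sin^2\delta$ we
get $B\ge2\nu\lambda\delta$. Therefore
$$
\nu(B-C)=\frac{4\nu(\lambda^2\delta^2-\sin^2\delta)}{B+C}
\le2(\lambda\delta-\sin\delta),
$$
and so $q\le(\lambda\delta-\sin\delta)/\tan\delta$. Let
$r=\delta/\tan\delta\in(0,1)$. The elementary inequality
$2\delta<\sin\delta+\tan\delta$ gives $q<r(\lambda-1)+(1-r)$. By convexity,
$$
q^2<r(\lambda-1)^2+1-r=1-2\kappa r .
$$
Now (\ref{gapq}) yields $\Delta E>2\kappa\delta$, which is (b).
\hfill$\square$
\end{subsec}

\section{Lifting a convex disk}

The next result applies to an arbitrary domain.

\begin{theorem}\label{criterion}
Let $G\subsetneq X$ be a domain and $f:G\to Y$ a $(1,M)$-isometry. Let $R>0$,
$1\le\lambda\le2$, and let $\gamma:J\to G$ be an injective path from $a$ to
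$b$ such that $f\circ\gamma$ is $\lambda R$-Lipschitz. Suppose that there is a
$1$-Lipschitz function $\xi:\partial G\to\R$ with
\begin{equation}\label{thick}
|\gamma(\tau)-z|^2>(R\sin\tau-\xi(z))^2+R^2\cos^2\tau
\end{equation}
for all $\tau\in J$ and $z\in\partial G$. Then
$$
d(f(a),f(b))\ge|a-b|\qquad\mbox{or}\qquad d(f(a),f(b))>\pi\kappa R .
$$
In particular, $f(a)\ne f(b)$.
\end{theorem}

\begin{proof}
After rescaling $X$ and $Y$ by the same factor we may assume that $R=1$. We
also assume that $d(f(a),f(b))<|a-b|$, and we prove the second inequality.

\smallskip
\emph{Step 1: the disk.} Apply Theorem \ref{resh} to the curve $f\circ\gamma$
followed by the geodesic from $f(b)$ to $f(a)$. We obtain $D$, $\Phi$ and a
$\lambda$-Lipschitz path $\Gamma:J\to\partial D$ from $p_-$ to $p_+$ with
$\Phi\circ\Gamma=f\circ\gamma$. The rest of the boundary curve joins $p_+$ to
$p_-$ and has length $d(f(a),f(b))\le|p_+-p_-|$. Hence it is the segment
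$I=[p_-,p_+]$, and
$$
|p_+-p_-|=d(f(a),f(b)).
$$
The path $\Gamma$ is locally injective, because $f\circ\gamma$ is. If $D$ were
a segment, then $\Gamma$ would be monotone, and $|p_+-p_-|$ would be the
length of $f\circ\gamma$. By (\ref{paths}) this length is at least $|a-b|$,
contrary to our assumption. So $D$ has interior points. After a reflection, if
necessary, we are in the setting of \ref{setting}.

\smallskip
\emph{Step 2: a maximal lift.} Let $K\subset D$ be a compact convex set with
$K\cap\partial D=I$. We call $K$ \emph{liftable} if there is a continuous
mapping $g:D\setminus K\to G$ with
$$
f\circ g=\Phi,\qquad g\circ\Gamma=\gamma\quad\mbox{on }\inte J .
$$
Each point of $D\setminus K$ is joined to $\Gamma(\inte J)$ by a segment in
$D\setminus K$, obtained by moving straight away from $p_-$. Thus
$D\setminus K$ is connected. Since $f$ is a local homeomorphism, $g$ is
unique.

There is a liftable obstacle. To see this, fix $o\in\inte D$. Since $J$ is
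compact, for small $\varepsilon>0$ the mapping
$(t,\tau)\mapsto\Phi(o+t(\Gamma(\tau)-o))$ has a continuous lift through $f$
on $[1-\varepsilon,1]\times J$ which equals $\gamma$ for $t=1$. Put
$Q=o+(1-\varepsilon)(D-o)$ and $K_0=\conv(I\cup Q)$. Every point of
$D\setminus K_0$ has the form $o+t(\Gamma(\tau)-o)$ with
$1-\varepsilon<t\le1$ and $\tau\in\inte J$, where $t$ and $\tau$ depend
continuously on the point. So $K_0$ is liftable.

By the uniqueness of $g$, the intersection of a chain of liftable sets is
liftable. Zorn's lemma gives a minimal liftable set $K\subset K_0$. Let $g$ be
its lift. By (\ref{paths}), $g$ is $1$-Lipschitz on every convex subset of
$D\setminus K$, and it does not increase the lengths of paths. If $K=I$, then
$g$ is $1$-Lipschitz on $\inte D$, hence on $D\setminus I$. This gives
$|a-b|\le|p_+-p_-|$, which is excluded. So $K$ is an obstacle.

\smallskip
\emph{Step 3: boundary values of the lift.} Since $X$ is complete and the cap
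$D_\sigma$ is convex, $g|D_\sigma$ has a limit $z(\sigma)\in\overline G$ at
$F(\sigma)$, and
\begin{equation}\label{cap}
|g(y)-z(\sigma)|\le|y-F(\sigma)|\quad\mbox{for }y\in D_\sigma .
\end{equation}
In particular,
\begin{equation}\label{visible}
|\gamma(\tau)-z(\sigma)|\le|\Gamma(\tau)-F(\sigma)|
\quad\mbox{for }\tau\in J_\sigma .
\end{equation}
This gives $z(0)=a$ and $z(\Sigma)=b$. A point of $D_\sigma$ belongs to
$D_{\sigma'}$ for all $\sigma'$ near $\sigma$. So (\ref{cap}) shows that $z$
is continuous on $[0,\Sigma]$.

Let $0<\sigma<\sigma'<\Sigma$. For small $t>0$ the arc of the parallel curve
$F+tn$ between these parameters lies in $D\setminus K$. Its length is
$s(\sigma')-s(\sigma)+t(\psi(\sigma')-\psi(\sigma))$. Letting $t\to0$, we get
\begin{equation}\label{zlip}
|z(\sigma)-z(\sigma')|\le|s(\sigma)-s(\sigma')| .
\end{equation}
By continuity this holds for all $\sigma,\sigma'\in[0,\Sigma]$.

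\smallskip
\emph{Step 4: if $\sigma$ is extreme, then $z(\sigma)\in\partial G$.} Let
$y\in D\setminus K$ tend to $F(\sigma)$. The point of $K$ nearest to $y$ is
$F(\sigma_y)$ for some $\sigma_y$ with $y\in D_{\sigma_y}$, and
$F(\sigma_y)\to F(\sigma)$. The boundary arc of $K$ passes through the extreme
point $F(\sigma)$ only once, so $s(\sigma_y)\to s(\sigma)$. By (\ref{cap}) and
(\ref{zlip}), $g(y)\to z(\sigma)$.

Suppose that $z(\sigma)\in G$. Then $f(z(\sigma))=\Phi(F(\sigma))$. Let $f$
map an open neighborhood $O$ of $z(\sigma)$ homeomorphically onto an open set.
Choose an open disk $\Omega\subset\inte D$ centered at $F(\sigma)$ so small
that $\Phi(\Omega)\subset f(O)$ and $g(\Omega\setminus K)\subset O$. Then
$(f|O)^{-1}\circ\Phi$ extends $g$ to $\Omega$. The compact convex set
$K'=\conv(K\setminus\Omega)$ contains $I$, and
$K\setminus K'\subset\Omega$. Hence $K'$ is liftable. But $F(\sigma)$ is an
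extreme point of $K$, so $F(\sigma)\notin K'$. This contradicts the minimality
of $K$.

\smallskip
\emph{Step 5: conclusion.} Put $x(0)=-1$, $x(\Sigma)=1$, and
$x(\sigma)=\xi(z(\sigma))$ for extreme $\sigma$. By (\ref{zlip}), $x$ is a
$1$-Lipschitz function of $s$ on the set of extreme parameters. By
(\ref{thick}) with $\tau=\mp\pi/2$, we have for extreme $\sigma$
$$
|x(\sigma)+1|<|z(\sigma)-a|\le s(\sigma),\qquad
|x(\sigma)-1|<|z(\sigma)-b|\le s(\Sigma)-s(\sigma).
$$
So $x$ remains $1$-Lipschitz in $s$ when the parameters $0$ and $\Sigma$ are
included. Extend it linearly in $s$ over the remaining intervals. Then
(\ref{xlip}) holds, and (\ref{far}) follows from (\ref{visible}) and
(\ref{thick}). Theorem \ref{plane} gives
$d(f(a),f(b))=|p_+-p_-|>\pi\kappa$.
\end{proof}

\section{Balls and half-spaces}

To apply Theorem \ref{criterion} we take for $\gamma$ a hyperbolic geodesic.

\begin{lemma}\label{arc}
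Let $U\subset X$ be a ball or a half-space, and let $a,b\in\partial U$ be
distinct. Let $\gamma:J\to\overline U$ be the circular arc or segment from $a$
to $b$ orthogonal to $\partial U$, parametrized with constant speed $R_0$.
Then the function
$$
\xi_0(z)=R_0\,\frac{|z-a|-|z-b|}{|a-b|}
$$
is $1$-Lipschitz, and for $\tau\in J$ and $z\in\partial U$
\begin{equation}\label{arcineq}
|\gamma(\tau)-z|^2\ge R_0^2-2R_0\xi_0(z)\sin\tau+\xi_0(z)^2 .
\end{equation}
Moreover, $|a-b|/\pi\le R_0\le|a-b|/2$. If $U$ is a half-space, then
$R_0=|a-b|/2$. If $U$ is a ball of radius $r$, then $R_0\le2r/\pi$.
\end{lemma}

\begin{proof}
The arc has length $\pi R_0\ge|a-b|$ and central angle $2\beta\in[0,\pi]$. For
a half-space it is a semicircle. For a ball of radius $r$ its length is
$2r\beta\cot\beta\le2r$, with the value $2r$ when $\beta=0$. In all cases its
curvature is at most $1/R_0$. So a subarc of length $R_0\theta$ has a chord of
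length at least $2R_0\sin(\theta/2)$. With $w=\gamma(\tau)$ this gives
\begin{equation}\label{chords}
|w-a|^2\ge2R_0^2(1+\sin\tau),\qquad|w-b|^2\ge2R_0^2(1-\sin\tau).
\end{equation}
In particular $|a-b|\ge2R_0$, and hence $\xi_0$ is $1$-Lipschitz.

Let $y\mapsto y'$ be the inversion in the unit sphere centered at $b$, so that
$|y_1'-y_2'|=|y_1-y_2|/(|y_1-b|\,|y_2-b|)$. It maps $\partial U$ onto a
hyperplane through $a'$, and $\gamma$ onto a ray from $a'$ orthogonal to this
hyperplane. Hence $|w'-z'|^2=|w'-a'|^2+|z'-a'|^2$ for $z\in\partial U$, that
is,
\begin{equation}\label{pyth}
|w-z|^2=|w-a|^2\,\frac{|z-b|^2}{|a-b|^2}+|w-b|^2\,\frac{|z-a|^2}{|a-b|^2}.
\end{equation}
By continuity this also holds if $w=b$ or $z=b$. The triangle inequality gives
$$
0\le\frac{R_0+\xi_0(z)}{2R_0}\le\frac{|z-a|}{|a-b|},\qquad
0\le\frac{R_0-\xi_0(z)}{2R_0}\le\frac{|z-b|}{|a-b|}.
$$
Inserting these bounds and (\ref{chords}) into (\ref{pyth}), we obtain
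$$
|w-z|^2\ge\frac{1+\sin\tau}2\,(R_0-\xi_0(z))^2
+\frac{1-\sin\tau}2\,(R_0+\xi_0(z))^2,
$$
which is (\ref{arcineq}).
\end{proof}

In the proofs below we assume, as we may, that $m=1$ and $M=\lambda$. The
assertions on sharpness are proved in Example \ref{winding}.

\begin{subsec}{Proof of Theorems \ref{main} and \ref{bilip}.}\label{mainproof}
First let $U$ be a ball or a half-space with $\overline U\subset G$, and let
$a,b\in\partial U$ be distinct. Take $\gamma$, $R_0$ and $\xi_0$ from Lemma
\ref{arc}. For $z\in\partial G$ let $z^*\in\partial U$ be the nearest point of
$\overline U$, and put $\xi(z)=\xi_0(z^*)$. This function is $1$-Lipschitz. By
the convexity of $U$,
$$
|\gamma(\tau)-z|^2\ge|\gamma(\tau)-z^*|^2+|z-z^*|^2>|\gamma(\tau)-z^*|^2 .
$$
So (\ref{arcineq}) implies (\ref{thick}) with $R=R_0$. By (\ref{paths}),
$f\circ\gamma$ is $\lambda R_0$-Lipschitz. Since
$|a-b|\ge2R_0>\pi\kappa R_0$, both alternatives of Theorem \ref{criterion}
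give
\begin{equation}\label{basic}
d(f(a),f(b))>\pi\kappa R_0 .
\end{equation}

Any two distinct points $a,b\in G$ lie on the boundary of a ball $U$ with
$\overline U\subset G$. Indeed, take a closed ball in $G$ which contains both.
Shrink it towards its center until one of the points reaches the boundary, and
then towards that point until the other does. Since $\pi R_0\ge|a-b|$,
inequality (\ref{basic}) gives $d(f(a),f(b))>\kappa|a-b|\ge0$. Thus $f$ is
injective and (\ref{twopoint}) holds with $c=1/2$.

Now let $G$ be a half-space and $a,b\in G$. Choose a half-space $U$ with
$a,b\in U$ and $\overline U\subset G$. Let $\alpha:[0,L]\to Y$ be the geodesic
from $f(a)$ to $f(b)$, parametrized by arc length. We already know that $f$ is
a homeomorphism onto an open set. By (\ref{paths}), $f^{-1}\circ\alpha$ is
$1$-Lipschitz on every interval where it is defined. If $\alpha$ stays in
$f(U)$, then $L\ge|a-b|$ and we are done.

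Otherwise let $t_1\le t_2$ be the first and the last parameter with
$\alpha(t)\notin f(U)$. As $t\uparrow t_1$ and as $t\downarrow t_2$, the path
$f^{-1}\circ\alpha$ has limits $a_1,b_1\in\partial U$, and
$$
f(a_1)=\alpha(t_1),\quad f(b_1)=\alpha(t_2),\quad
|a-a_1|\le t_1,\quad|b-b_1|\le L-t_2 .
$$
By (\ref{basic}) with $R_0=|a_1-b_1|/2$ we have
$t_2-t_1\ge\frac\pi2\kappa|a_1-b_1|$; this is trivial if $a_1=b_1$. Since
$\pi\kappa/2<1$, adding the three estimates gives
$L\ge\frac\pi2\kappa|a-b|$. This is (\ref{twopoint}) with $c=\pi/4$.
\hfill$\square$
\end{subsec}

\begin{subsec}{Proof of Theorem \ref{radius}.}
Let $a,b\in B(0,\rho)$ be distinct. As in \ref{mainproof}, they lie on the
boundary of a ball $U=B(y,r)$ with $|y|+r<\rho$. The mapping $f$ is defined in
$B(y,1-|y|)$, and $t=r/(1-|y|)<\rho$. After a translation and a rescaling we
may therefore assume that $G=B(0,1)$ and $U=B(0,t)$. Take $\gamma$, $R_0$ and
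$\xi_0$ from Lemma \ref{arc}, and put
$$
R_1^2=\frac{R_0^2}t+(1-t)^2 .
$$
The right side of (\ref{radcond}) is strictly decreasing in $\rho$, and
$R_0\le2t/\pi$. Hence
$$
\lambda^2<\frac4t+\pi^2\Big(\frac1t-1\Big)^2\le\frac{4R_1^2}{R_0^2}.
$$
So we can choose $R$ with $\max\{R_0/\sqrt t,\ \lambda R_0/2\}\le R<R_1$.
For $|z|=1$ let
$$
\xi(z)=\frac{R_0}{tR}\,\xi_0(tz).
$$
Then $\xi$ is $1$-Lipschitz and $\xi(z)^2\le\xi_0(tz)^2/t$. For
$w=\gamma(\tau)$ we have $|w|\le t$, and so
$$
|w-z|^2=\frac{|w-tz|^2}t+(1-t)\Big(1-\frac{|w|^2}t\Big)
\ge\frac{|w-tz|^2}t+(1-t)^2 .
$$
Together with (\ref{arcineq}) this gives
$$
|w-z|^2\ge R_1^2-2R\,\xi(z)\sin\tau+\xi(z)^2 ,
$$
and (\ref{thick}) follows because $R<R_1$. The path $f\circ\gamma$ is
$2R$-Lipschitz. Theorem \ref{criterion}, with $2$ in place of $\lambda$, shows
that $f(a)\ne f(b)$.

Finally, (\ref{radcond}) holds for $\lambda=2$, $\rho=1$, and for
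$\rho=\pi/(\pi+\lambda)$. This gives the lower bounds for $\rho(\lambda)$.
\hfill$\square$
\end{subsec}

We record a consequence in which local injectivity is not assumed. A mapping
of a domain of $\R^n$ into $\R^n$ is called \emph{$L$-BLD} if it is
continuous, discrete, open and sense-preserving, and if it changes the length
of every path by a factor between $1/L$ and $L$. Kauranen, Luisto and Tengvall
\cite{klt} proved that an $L$-BLD mapping with $L<\sqrt2$ is a local
homeomorphism. It is then a $(1/L,L)$-isometry, and Theorem \ref{bilip} gives
a global version of their result.

\begin{corollary}
Let $f$ be an $L$-BLD mapping of a ball of $\R^n$, $n\ge2$, with $L<\sqrt2$.
Then for all points $a,b$ of the ball
$$
\tfrac12L(2-L^2)\,|a-b|\le|f(a)-f(b)|\le L\,|a-b| .
$$
\end{corollary}

\section{Sharpness of the bounds}

\begin{example}\label{winding}
Write $X$ as an orthogonal sum $\C\oplus X'$, and let
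$H=\{(\zeta,x'):\operatorname{Im}\zeta>0\}$. For $\lambda\ge1$ define
$$
f_\lambda(re^{i\theta},x')=(re^{i\lambda\theta},x'),\qquad r>0,\quad0<\theta<\pi .
$$
This is a local diffeomorphism of $H$. It stretches by $\lambda$ in the
angular direction and by $1$ in the orthogonal directions, so it is a
$(1,\lambda)$-isometry. The half-space $H$ contains the unit ball $B_0$ with
center $(i,0)$.

Let $\lambda>2$. The two points with $x'=0$, $r=\cos(\pi/\lambda)$ and
$\theta=\pi/2\pm\pi/\lambda$ have the same image. Both lie at distance
$\sin(\pi/\lambda)<1$ from $(i,0)$. This proves the last assertion of Theorem
\ref{main} and the upper bound in Theorem \ref{radius}.

Let $\lambda\le2$. The points $a=(re^{i\theta},0)$ and
$b=(re^{i(\pi-\theta)},0)$ with $r=\sin\theta$ lie in $B_0$. As $\theta\to0$,
$$
\frac{|f_\lambda(a)-f_\lambda(b)|}{|a-b|}
=\frac{\sin(\lambda(\pi/2-\theta))}{\cos\theta}\longrightarrow
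\sin\frac{\lambda\pi}2 .
$$
This proves the last assertion of Theorem \ref{bilip}.
\end{example}

Our results determine the critical ratio exactly. They leave open the exact
values of the two other extremal quantities.

\begin{problem}
\begin{enumerate}
\item Is $\rho(\lambda)=\sin(\pi/\lambda)$ for all $\lambda>2$? By Theorem
\ref{radius} this is true for $\lambda=2$ and asymptotically as
$\lambda\to\infty$.
\item Find the best constant in (\ref{twopoint}) for $1<\lambda<2$. Does it
depend on the dimension?
\end{enumerate}
\end{problem}

\begin{thebibliography}{KLT}

\bibitem[AKP]{akp}
{\sc S. Alexander, V. Kapovitch and A. Petrunin:}
\emph{Alexandrov geometry: foundations},
Graduate Studies in Mathematics 236, Amer. Math. Soc., 2024.

\bibitem[BL]{bl}
{\sc Y. Benyamini and J. Lindenstrauss:}
\emph{Geometric nonlinear functional analysis, Vol.~1},
Colloquium Publications 48, Amer. Math. Soc., 2000.

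\bibitem[ES]{es}
{\sc M. Edelstein and B. Schwarz:}
\emph{On the length of linked curves},
Israel J. Math. 23 (1976), 94--95.

\bibitem[Geh]{geh}
{\sc F. W. Gehring:}
\emph{Injectivity of local quasi-isometries},
Comment. Math. Helv. 57 (1982), 202--220.

\bibitem[G1]{g1}
{\sc J. Gevirtz:}
\emph{On the univalence of quasi-isometric mappings},
Rev. Colombiana Mat. 7 (1973), 125--132.

\bibitem[G2]{g2}
{\sc J. Gevirtz:}
\emph{A sharp condition for univalence in Euclidean spaces},
Proc. Amer. Math. Soc. 57 (1976), 261--265.

\bibitem[G3]{g3}
{\sc J. Gevirtz:}
\emph{Injectivity of quasi-isometric mappings of balls},
Proc. Amer. Math. Soc. 85 (1982), 345--349.

\bibitem[J1]{j1}
{\sc F. John:}
\emph{On quasi-isometric mappings, I},
Comm. Pure Appl. Math. 21 (1968), 77--110.

\bibitem[J2]{j2}
{\sc F. John:}
\emph{On quasi-isometric mappings, II},
Comm. Pure Appl. Math. 22 (1969), 265--278.

\bibitem[KLT]{klt}
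{\sc A. Kauranen, R. Luisto and V. Tengvall:}
\emph{On BLD-mappings with small distortion},
Complex Anal. Synerg. 7 (2021); arXiv:1909.08860.

\bibitem[MS]{ms}
{\sc O. Martio and J. Sarvas:}
\emph{Injectivity theorems in plane and space},
Ann. Acad. Sci. Fenn. Ser. A I Math. 4 (1978/79), 383--401.

\bibitem[R]{r}
{\sc Yu. G. Reshetnyak:}
\emph{Inextensible mappings in a space of curvature no greater than $K$},
Siberian Math. J. 9 (1968), 683--689.

\end{thebibliography}

\end{document}
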